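\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}{\operatorname{av}}

\title{Stable naked singularities for the nonlinear wave equation coupled to Einstein's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that weak cosmic censorship fails in spherical symmetry for the system
\[
R_{\mu\nu}=2\partial_\mu\phi\,\partial_\nu\phi+2V(\phi)g_{\mu\nu},\qquad \Box_g\phi=V'(\phi)
\]
in $3+1$ dimensions, where $\phi$ is one real scalar field and $V\ge0$ is a suitable smooth potential of exponential growth. There is a nonempty \emph{open} set of smooth, asymptotically flat, spherically symmetric data all of which form a naked singularity. The dominant energy condition holds, and the mass ratio $2m/r$ stays as small as we please. For $V=0$, Christodoulou \cite{Ch99} proved that naked singularities are unstable. The main step is to construct an open set of incoming waves which reproduces itself at a smaller scale. We obtain it by matching explicit limit problems in null coordinates and showing that the resulting map has an attracting fixed point. The monotonicity of the Hawking mass then controls the solution up to null infinity.
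\par{\bf Keywords:} nonlinear wave equation, Einstein equations, weak cosmic censorship, naked singularity, null coordinates.
\end{abstract}

\section{Introduction}

We study spherically symmetric solutions of
\begin{equation}\label{ES}
R_{\mu\nu}=2\kappa\big(\partial_\mu\phi\,\partial_\nu\phi+V(\phi)g_{\mu\nu}\big),\qquad \Box_g\phi=V'(\phi),
\end{equation}
where $V$ is smooth and nonnegative, so that the dominant energy condition holds. Replacing $\phi$ by $\sqrt\kappa\,\phi$ and $V$ by $\kappa V(\cdot/\sqrt\kappa)$ reduces any coupling constant $\kappa>0$ to $\kappa=1$. As in \cite{Ch86,Chae} we use Bondi coordinates,
\[
g=-AB\,du^2-2A\,du\,dr+r^2d\omega^2,\qquad A=B=1\ \text{ at } r=0 .
\]
With $h=\partial_r(r\phi)$, the system becomes
\begin{equation}\label{Bondi}
\begin{gathered}
A_r=\kappa r\phi_r^2A,\qquad (rB)_r=A\big(1-2\kappa r^2V(\phi)\big),\\
h_u-\tfrac12Bh_r=\tfrac12B_r(h-\phi)-\tfrac12rAV'(\phi).
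\end{gathered}
\end{equation}
The Hawking mass $m$ is given by $1-2m/r=B/A$. The free datum is a function $\phi_0\in C^\infty([0,\infty))$ on the cone $u=0$. We measure it in the norm
\[
\|\phi_0\|_X=\sum_{j\le3}\sup_r\,(1+r)^{j+1}|\phi_0^{(j)}(r)| .
\]

We begin with what is known. When the metric is prescribed, solutions of the defocusing equation $\Box_g\phi=\phi^5$ stay smooth. This is due to Struwe \cite{Struwe} and Grillakis \cite{Grillakis} in Minkowski space. Zhou and Lai \cite{ZL} treated time dependent metrics, by showing with a null frame that the energy does not concentrate at the vertex of a cone. Beyond the critical power, Tao \cite{Tao} constructed blow-up in three dimensions for systems with a specially chosen potential. For pure powers in higher dimensions, blow-up was obtained by Shao, Wei and Zhang \cite{SWZ,SWZ2} and by Cadiot, Ionescu and Palasek \cite{CIP}.

When the time dependent metric is generated by the wave itself, singularities do form. The central question is then Penrose's weak cosmic censorship conjecture \cite{Penrose}: for generic data, singularities should be invisible from infinity. In the formulation of \cite{ChCQG}, future null infinity should be complete. For \eqref{ES} with $V=0$, Christodoulou constructed naked singularities from data of limited regularity \cite{Ch94}, and proved that they are non-generic in a class of bounded variation \cite{Ch99}. The role of regularity in this instability is studied in \cite{Singh}. Choptuik's critical solution \cite{Choptuik} is reached numerically by tuning a parameter. Naked singularities have also been constructed in vacuum \cite{RS}, for dust \cite{Ch84} and for perfect fluids \cite{GHJ}.

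For scalar fields with a potential bounded below, Dafermos \cite{Dafermos} showed that a first singularity in the untrapped region can only occur at the centre. Hertog, Horowitz and Maeda \cite{HHM} proposed, on heuristic grounds, generic violations for certain potentials taking negative values. Bizo\'n and Wasserman \cite{BW} obtained naked singularities for wave maps by coupling self-similar flat solutions weakly to gravity. To our knowledge, no open set of smooth data leading to naked singularities was known for \eqref{ES} with any $V\geq0$. Our result provides one.

\medskip\noindent
{\bf Theorem 1.1.} {\it Let $\kappa=1$ and $0<\eta<1$. There are a smooth potential $V\ge0$, a function $\phi_*\in C_c^\infty([0,\infty))$ and $\ep_*>0$ with the following properties. The potential vanishes for $\phi\le0$ and equals $e^{\lambda\phi}\Pi(\phi)$ for $\phi\ge0$, with $\lambda>0$ and $\Pi$ periodic. For every smooth $\phi_0$ with $\|\phi_0-\phi_*\|_X<\ep_*$ there is $u_*<\infty$ such that \eqref{Bondi} has a smooth solution on $[0,u_*)\times[0,\infty)$, and:
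\begin{itemize}
\item[(i)] $0\le 2m/r\le\eta$ everywhere, so no sphere of symmetry is trapped;
\item[(ii)] the invariant $R_{\mu\nu}R^{\mu\nu}-\frac14(R^\mu_\mu)^2$ is unbounded on the centre as $u\to u_*$;
\item[(iii)] future null infinity is incomplete: the incoming radial null geodesics leaving $u=0$ with $dr/ds=-1$ have uniformly bounded affine length.
\end{itemize}}

Thus Christodoulou's censorship theorem has no analogue for smooth data and general nonnegative potentials. Neither the dominant energy condition nor genericity of the smooth spherically symmetric data is enough.

The theorem has the following limits. The potential is constructed for the purpose and is not monotone. Openness holds within spherical symmetry and in the topology of $X$, not in the rough topology of \cite{Ch99}. The proof also works for $\kappa=0$, where it gives stable radial blow-up for $\Box\phi=V'(\phi)$. So it does not contradict versions of the conjecture which admit only matter that is regular in Minkowski space.

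We prove the theorem for small $\kappa$ and then rescale. The singularity is the limit of infinitely many similar stages. In each stage the length scale is multiplied by $\delta$ and the field increases by $\Delta$. Throughout, $\gamma=1/4$.

\medskip\noindent
{\bf Lemma 1.2.} ({\bf Reproduction lemma}) {\it There are $R>1$, $0<\delta<1/(8R)$, $\Delta>0$, a smooth $W\ge0$ supported in $[0,\Delta)$, and a bounded set $\mathcal O\subset C^{1,\gamma}[0,R]$ with a smooth function in its interior, such that the following holds for
\begin{equation}\label{pot}
V(\phi)=\sum_{j\ge0}\delta^{-2j}W(\phi-j\Delta),
\end{equation}
all small $\kappa$ and all $n\geq 0$. Suppose that smooth data on the cone $u=u_n$ satisfy
\begin{equation}\label{ind}
h(u_n,\delta^n\,\cdot\,)-n\Delta\in\mathcal O .
\end{equation}
Then \eqref{ind} holds with $n+1$ in place of $n$ at a time $u_{n+1}\in(u_n,u_n+2(R-1)\delta^n]$. The past of $\{u=u_{n+1},\,r\le R\delta^{n+1}\}$ meets $u=u_n$ within $r\le R\delta^n$. In this past, for $u\ge u_n$, the solution is smooth and $|A-1|+|B-1|\le C\kappa$.}

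\medskip
The mechanism is as follows. An incoming wave is reflected by a barrier of the potential. It first reaches a certain level on the barrier at a point away from the centre, where its gradient is null. A very small and steep dip in the potential, placed at that level, acts only on a thin bunch of incoming rays. It writes on them a new wave of comparable amplitude and much smaller width, which goes on to meet the next barrier. The difficulty is to make this process stable with respect to the amplitude and width of the wave.

The idea of treating the potential as something to be chosen is Tao's \cite{Tao}. Treating gravity as a scale invariant perturbation follows \cite{BW}, and the renormalization viewpoint comes from the study of critical collapse \cite{Choptuik}.

To see that no black hole hides the singularity, we need a second lemma.

\medskip\noindent
{\bf Lemma 1.3.} ({\bf Non-concentration of the mass}) {\it Suppose that \eqref{ind} holds for $n=0$, $u_0=0$, and that $\int_0^\infty r^2(\phi_0'^2+V(\phi_0))\,dr\le E$. If $\kappa$ is small, depending on $E$, then the solution is smooth on $[0,u_*)\times[0,\infty)$, where $u_*=\lim u_n$. Moreover $0\le2m/r\le C\kappa$, and $0<B\le A\le2^{n+1}$ for $u_n\le u\le u_{n+1}$.}

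\medskip
The exact form of the potential is not essential, as the following extension shows.

\medskip\noindent
{\bf Theorem 1.4.} {\it There is $\ep>0$ such that the conclusions (i)--(iii) remain true, for the same data, when $V$ is replaced by any smooth $\widetilde V\ge0$ with $\widetilde V=O(\phi^4)$ at $0$ and}
\[
|(\widetilde V-V)^{(j)}(\phi)|\le\ep e^{\lambda\phi}\qquad(\phi\ge-1,\ j\le4).
\]

For example, take $\widetilde V=V+\ep'\phi^6$ with $\ep'$ small, and rescale lengths. This gives stable naked singularities for $\Box_g\phi=\phi^5+\Lambda V'(\phi)$, with a constant $\Lambda$. The corresponding potential vanishes only at $\phi=0$.

In Section 2 we construct $W$ and $\mathcal O$ by working in null coordinates on Minkowski space. Section 3 adds gravity and proves Lemmas 1.2 and 1.3 and the two theorems. Constants $C$ may change from line to line.

\section{Null coordinates}

In this section $\kappa=0$. Put $u=t-r$, $v=t+r$, $d=v-u$ and $N=V'/4$. Write $\av_{[u,v]}$ for the mean over an interval. The radial equation is
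\begin{equation}\label{flat}
\partial_uh=-d\,N(\phi),\qquad \phi(u,v)=\av_{[u,v]}h(u,\cdot).
\end{equation}
We solve it on the triangle $-L_0\le u\le v\le L_1$ with data $h(-L_0,v)=H(v)$, and call $H$ the \emph{profile}. For $N=0$ the solution is $\Phi=\av_{[u,v]}H$.

Since $d\phi_v=h-\phi$, we have
\begin{equation}\label{huv}
\partial_u\partial_vh=-N(\phi)-N'(\phi)(h-\phi).
\end{equation}
The outgoing quantity $-\partial_u(d\phi)$ equals $h$ on the axis and has $v$-derivative $dN(\phi)$. Gronwall's inequality now gives the following. If $N$ and $N'$ are bounded, the solution exists on the whole triangle. It depends continuously on $(H,N)\in C^1\times C^1$, in $C^1$ everywhere and in $C^2$ away from the axis.

\medskip\noindent
{\bf Theorem 2.1.} {\it There are $L_0,L_1,\Delta,\rho>0$, a compact family $\mathcal F$ of smooth profiles and, for every small $\delta$, a smooth $W\ge0$ supported in $[0,\Delta)$, with the following property. Let $n\ge0$, take the potential
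\[
V_n=\sum_{j\ge-n}\delta^{-2j}W(\cdot-j\Delta),
\]
and let $H$ be within distance $\rho$ of $\mathcal F$ in $C^{1,\gamma}[-L_0,L_1]$. Then there is $\bar v\in(0,L_1-2)$ such that the solution exists and satisfies $\phi\le\Delta/2$ for
\[
u\le\bar v-\delta L_0,\qquad v\le\bar v+\delta(L_1+1),
\]
and the profile $y\mapsto h(\bar v-\delta L_0,\bar v+\delta y)-\Delta$ is within distance $\rho/2$ of $\mathcal F$.}

\medskip
The proof needs four lemmas. We say that $\phi$ has a \emph{first contact} with the level $a$ at $(\bar u,\bar v)$, where $-L_0<\bar u<\bar v<L_1$, if $\phi=a$ at this point, $\phi<a$ at all other points with $v\le\bar v$, and
\[
\sigma:=\phi_v(\bar u,\bar v)>0,\qquad c:=-\tfrac12\phi_{uu}(\bar u,\bar v)>0 .
\]
The \emph{contact data} are $(b,\bar d,\sigma,c)$, where $b=\phi(\bar v,\bar v)$ and $\bar d=\bar v-\bar u$. By the implicit function theorem, a first contact persists under $C^1$ perturbations of $(H,N)$, and its data vary continuously.

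In this section $g$ denotes a smooth function of one variable, bounded with all its derivatives and vanishing on $(-\infty,0]$. Near a first contact we shall meet the \emph{inner problem}
\begin{equation}\label{inner}
\psi(x,y)=\sigma y-cx^2+\int_{-\infty}^y\!\int_{-\infty}^xg(\psi)\,dx'dy',\qquad
\Theta^g_{\sigma,c}(y)=\int_\R g(\psi(x,y))\,dx .
\end{equation}
Here $\psi=\sigma y-cx^2$ if $y\le0$ or $x\le-\sqrt{\sigma y/c}$, so this is an ordinary Goursat problem. For bounded $y$ we have $\psi\le C(1+|x|)-cx^2$. Hence $g(\psi)$ has bounded support in $x$.

\medskip\noindent
{\bf Lemma 2.2.} {\it Let $(H_i,N_i)$ be bounded in $C^{1,\gamma}$ and converge in $C^1$ to $(H,N)$. Suppose that the solution for $(H,N)$ has a first contact with $a$, with data $(b,\bar d,\sigma,c)$. Let $(\bar u_i,\bar v_i)$ be the contact point for $(H_i,N_i)$. Fix $M,L>0$ and $s_0\le L$, and put $H^+=b+\bar d\,\Theta^g_{\sigma,c/M^2}$. Assume
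\begin{equation}\label{below}
\sup\{\av_{[s,y]}H^+:\ s\le s_0,\ s\le y\le L\}<a .
\end{equation}
Let $\delta_i\to0$, and let $\phi,h$ be the solution with profile $H_i$ and force
\[
N_i(\phi)-M\delta_i^{-1/2}g\big((\phi-a)/\delta_i\big),
\]
in the region $u\le\bar v_i+\delta_is_0$, $v\le\bar v_i+\delta_iL$. Write $u=\bar u_i+\delta_i^{1/2}x/M$ and $v=\bar v_i+\delta_iy$. Then, for large $i$:
\begin{itemize}
\item[(a)] $\phi<a$ outside a fixed box $|x|\le x_0$, $0\le y\le L$, and $(\phi-a)/\delta_i$ converges in $C^2_{\rm loc}$ to the solution of \eqref{inner} with parameters $(\sigma,c/M^2)$;
\item[(b)] for fixed $s\le s_0$, $h(\bar v_i+\delta_is,\bar v_i+\delta_iy)\to H^+(y)$ in $C^{1,\gamma}[s,L]$.
\end{itemize}}

\noindent{\bf Proof.} We drop the index $i$. Let $\phi^0,h^0$ be the solution without the new force, and let $D=h-h^0$. Then $D=0$ for $y\le0$, and therefore
\begin{equation}\label{diff}
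d\,|\phi-\phi^0|(u,v)\le L\delta\sup|D(u,\cdot)| .
\end{equation}
Fix $u'$ strictly between the limits of $\bar u$ and $\bar v$. For $u\le u'$ and $0\le y\le L$, the first contact gives
\[
\phi^0\le a+C\delta-(u-\bar u)^2/C .
\]
As long as $|D|\le D_0$, where $D_0\ge1$, it follows from \eqref{diff} that $\phi\geq a$ only for $|x|\le C\sqrt{D_0}$. Then \eqref{flat} gives $|D|\le C\sqrt{D_0}+CD_0\delta$. This improves the assumption if $D_0$ is large. So $D$ is bounded for $u\le u'$, and there the new force acts only in a fixed box.

On bounded sets of $(x,y)$, the function $\psi=(\phi-a)/\delta$ satisfies
\[
\psi=\frac{\phi^0-a}{\delta}+\iint\frac{d'}{d}\,g(\psi)\,dx'dy'
-\frac1{\delta d}\iint d'\big(N(\phi)-N(\phi^0)\big)\,du'dv',
\]
where $d'$ is the value of $d$ at the point of integration. The first term tends to $\sigma y-cx^2/M^2$ in $C^2$. In the last term the integrand is $O(\delta)$ with bounded first derivatives in $(u,v)$, and the domain has sides $O(\delta^{1/2})$ and $O(\delta)$. So this term is $O(\delta)$ in $C^2$ as a function of $(x,y)$. Gronwall's inequality gives uniform convergence of $\psi$. Differentiating the equation gives convergence in $C^2$.

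Consequently the contribution of the new force to $h(u',\cdot)$, namely $\int d\,g(\psi)\,dx$, tends to $H^+-b$ in $C^2$. For $u\ge u'$, as long as $\phi<a$, \eqref{diff} shows that $D$ changes by $O(\delta)$. Hence at $u=\bar v+\delta s$,
\[
\phi=\phi^0+\av_{[s,y]}(H^+-b)+o(1).
\]
If $-s$ is large, the mean is small, while $\phi^0$ stays a fixed distance below $a$. If $s$ is bounded, then $\phi^0\to b$ and \eqref{below} applies. So $\phi<a$ persists, which proves (a).

By \eqref{huv}, the remaining part $H-\int dN(\phi)\,du$ of $h$ has $y$-derivative
\[
\delta H'-\delta\int\big(N(\phi)+N'(\phi)(h-\phi)\big)\,du .
\]
This is $O(\delta)$. Thus $h_y$ is bounded, and by averaging so is $\phi_y$. The same expression is then $O(\delta)$ in $C^\gamma$. The remaining part therefore tends to the constant $b$ in $C^{1,\gamma}$, which proves (b). \qed

\medskip
Fix a smooth nondecreasing $g_1$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $g_\ep=g_1(\cdot/\ep)$. Define $\Theta=0$ for $y\le0$ and, for $y>0$,
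\begin{equation}\label{Theta}
\Theta=z+\sqrt y,\qquad z^2=y+\int_0^y\Theta,\qquad z>0 .
\end{equation}
Since $z\ge\sqrt y$ and $y^{-1/2}$ is locally integrable, Picard iteration gives a unique solution. It is smooth for $y>0$, and $z'=\frac12+(1+\sqrt y)/(2z)$. This gives first $z\ge y/2$, and then $z=y/2+O(\sqrt y)$. Hence
\begin{equation}\label{asym}
\Theta'\ge\tfrac12+\tfrac12y^{-1/2}\quad(y>0),\qquad
\Theta'=\tfrac12+\tfrac32y^{-1/2}+O(y^{-1})\quad(y\ge1).
\end{equation}

\medskip\noindent
{\bf Lemma 2.3.} {\it (a) As $\ep\to0$, $\Theta^{g_\ep}_{\sigma,c}(y)\to\sigma\Theta(y/\sigma c)$ locally uniformly on $\R$ and in $C^1_{\rm loc}(0,\infty)$. The convergence is locally uniform in $\sigma,c>0$.

(b) If $\ep$ is small, the solution $\psi$ of \eqref{inner} with $g=g_\ep$ has a first contact with the level $1$, with $(x,y)$ in the role of $(u,v)$. At the contact point,
\[
\big(\psi_y,\ -\tfrac12\psi_{xx},\ \Theta^{g_\ep}_{\sigma,c}\big)\to\big((2c)^{-1/2},\ 2c,\ 2(2c)^{-1/2}\big)
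\]
if first $\ep\to0$ and then $\sigma\to0$. The first limit is locally uniform in $(\sigma,c)$, and the second in $c$.}

\medskip\noindent{\bf Proof.} The solutions are locally uniformly Lipschitz and satisfy $\psi_y\ge\sigma$. So the zero set of any limit $\psi$ has measure zero, and $\psi$ solves \eqref{inner} with $g=\mathbf 1_{(0,\infty)}$.

Where $\psi\le0$ we have $\psi_x=-2cx$. Hence for $y>0$ the set $\{\psi(\cdot,y)>0\}$ is an interval $(x_-,x_+)$ containing $0$, and it grows with $y$. Evaluating \eqref{inner} at its ends gives
\[
cx_-^2=\sigma y,\qquad cx_+^2=\sigma y+\int_0^y(x_+-x_-).
\]
This is \eqref{Theta} after scaling. The limit is therefore unique, and $x_+-x_-=\sigma\Theta(y/\sigma c)$.

Each horizontal or vertical line meets $\{\psi=0\}$ in at most two points. By dominated convergence, the first derivatives of the solutions also converge locally uniformly, and so does $\Theta^{g_\ep}_{\sigma,c}$. Next,
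\[
\partial_y\Theta^{g_\ep}_{\sigma,c}=\int g_\ep'(\psi)\psi_y\,dx,\qquad
\psi_{xx}=-2c+\int_0^yg_\ep'(\psi)\psi_x\,dy' .
\]
Use $\psi$ as the variable of integration. The first integral tends to $x_+'-x_-'$ for $y>0$, which proves (a). The second tends to $-y_+'(x)$ for $0<x<x_+(y)$, where $y_+$ is the inverse of $x_+$.

For the limit solution, $\psi_x>0$ if $x\le0<y$, and $\psi_x<0$ if $x\ge x_+$. In between,
\[
\psi_x=y-y_+(x)-2cx,\qquad\psi_y=\sigma+x-x_-(y),\qquad\psi_{xx}=-2c-y_+'(x)<0 .
\]
So $\psi(\cdot,y)$ has a unique, nondegenerate maximum, whose value increases with $y$. This gives a first contact with the level $1$, for the limit and for small $\ep$.

As $\sigma\to0$ we have $x_-\to0$ and, by \eqref{asym}, $y_+\to2cx$ in $C^1_{\rm loc}(0,\infty)$. Thus $\psi\to xy-2cx^2$ on $0<x<y/2c$. This function first reaches $1$ at $y=\sqrt{8c}$, $x=(2c)^{-1/2}$, and the values there are those stated in (b). \qed

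\medskip
We now produce a first contact by reflection at a thin wall. For the free solution put $K=\Phi_u\Phi_v$. On $\{\Phi=0\}$, away from the axis, $K=-H(u)H(v)/d^2$.

Given $K_*>0$, call a continuous profile $H$ \emph{admissible} if there are $0<s_1<\bar u<\bar v<L_1-2$ such that:
\begin{itemize}
\item $H<0$ on $[-L_0,s_1]$, and $H$ is $C^1$ with $H'>0$ on $[s_1,L_1]$;
\item $\Phi(\bar u,\bar v)=0$;
\item along the arc $\{\Phi=0\}$, parametrized by $v$ and starting from the axis, $K<K_*$ for $v<\bar v$, $K(\bar v)=K_*$ and $K'(\bar v)>0$.
\end{itemize}
We then set $P=-H(\bar u)>0$ and $Q=H(\bar v)>0$. Admissibility persists, and $P,Q$ vary continuously, under perturbations which are small both uniformly and in $C^1[s_1,L_1]$.

Let $W_0$ be smooth with bounded derivatives. Assume that $W_0=0$ on $(-\infty,0]$, $W_0'>0$ on $(0,\infty)$, $W_0(1)=2K_*$ and $W_0'(1)=8$.

\medskip\noindent
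{\bf Lemma 2.4.} {\it Let $H$ range over a set of admissible profiles which is compact in $C^\infty$. For small $\nu$, the solution with potential $W_0(\phi/\nu)$ has a first contact with the level $\nu$. Uniformly as $\nu\to0$, the contact point tends to $(\bar u,\bar v)$ and}
\[
(b,\ \bar d,\ \sigma,\ \nu c)\to\big(-Q,\ \sqrt{PQ/K_*},\ 0,\ P/Q\big).
\]

\noindent{\bf Proof.} We work in a backward cone slightly larger than $\{v\le\bar v\}$. There the set $\{\Phi\ge0\}$ lies in $\{u>s_1\}$, where $\Phi_u,\Phi_v>0$. So the level sets of $\Phi$ in this set are smooth spacelike hypersurfaces of $\R^{1+3}$, and $\phi=\Phi$ where $\Phi\le0$.

Take $\tau=\Phi/\nu$ and the Cartesian space variables as coordinates, and write $\phi=\nu\xi$. Since $\Box\Phi=0$, the equation becomes
\[
4K\xi_{\tau\tau}-2\nu\nabla\Phi\cdot\nabla\xi_\tau-\nu^2\nabla^2\xi+W_0'(\xi)=0,\qquad
\xi=0,\ \xi_\tau=1\ \text{ at }\tau=0 ,
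\]
where $\nabla^2$ is the spatial Laplacian. The coefficients are smooth functions of $\nu\tau$ and the space variables.

Divide by $K$, commute with spatial derivatives, and use the energy $\int(\xi_\tau^2+\nu^2|\nabla\xi|^2/4K+\xi^2)$, localizing by finite speed of propagation. Each commutator carries the power of $\nu$ needed to be controlled by this energy. Hence all derivatives of $\xi$ are bounded on bounded intervals of $\tau$, uniformly in $\nu$. It follows that $\xi$ converges in $C^\infty$ to the solution of
\[
4K\xi_{\tau\tau}+W_0'(\xi)=0,\qquad 2K\xi_\tau^2+W_0(\xi)=2K,
\]
with $K$ evaluated on $\{\Phi=0\}$.

This solution rises to the nondegenerate maximum $W_0^{-1}(2K)$. At some fixed time $\tau_0$ it is negative and has velocity $-1$. So the Cauchy data of $\phi$ on $\{\Phi=\nu\tau_0\}$ converge smoothly to those of $-\Phi$. The free wave with these data decreases in $t$, hence stays negative, and hence equals $\phi$. Thus $\phi\to-\Phi$ beyond this hypersurface. In particular $\phi(v,v)\to-H(v)$ for $v$ near $\bar v$.

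On an incoming ray with $v$ near $\bar v$, $\phi$ has a unique, nondegenerate maximum. Its value divided by $\nu$ tends to $W_0^{-1}(2K(v))$ in $C^1$. On the earlier rays $\phi/\nu$ stays below $1$, because $K<K_*$. Since $K'(\bar v)>0$, we obtain a first contact with $0<\sigma\le C\nu$. At the contact point
\[
\nu\phi_{uu}\to-\frac{W_0'(1)}{4K}\Phi_u^2=-\frac{2\Phi_u}{\Phi_v}=-\frac{2P}{Q}.
\]
Finally, $PQ/d^2=K_*$ at $(\bar u,\bar v)$. \qed

\medskip
We shall apply Lemma 2.4 once and Lemma 2.2 twice. The first application of Lemma 2.2 replaces the small and sensitive quantity $\sigma$ by one that depends only on $P$ and $Q$. The second writes the new profile.

The limit of this process is explicit. For $\theta=(b,\bar d,\sigma,c)$ put
\[
H_\theta(y)=b+\bar d\sigma\,\Theta(y/\sigma c).
\]
Given positive constants $K_*,\Delta,q_0,\omega$, define for admissible $H$
\begin{equation}\label{T}
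\mathcal T(H)=\left(-\Delta-Q+\frac{2Q}{q_0},\ \sqrt{\frac{PQ}{K_*}},\
\frac1{q_0}\sqrt{\frac{K_*Q}{P}},\ \frac{q_0P}{Q\sqrt{K_*\omega}}\right).
\end{equation}
The next lemma is the source of the stability.

\medskip\noindent
{\bf Lemma 2.5.} {\it The constants $K_*,\Delta,\omega,L_1$ and $q_0>8$ can be chosen so that $\theta\mapsto\mathcal T(H_\theta)$ has a fixed point $\theta_0$, with $Q=1$, at which its differential has spectral radius less than one.}

\medskip\noindent{\bf Proof.} {\it The fixed point.} For $0<u<v$ write
\[
\mu=\av_{[u,v]}\Theta,\quad p=\mu-\Theta(u),\quad q=\Theta(v)-\mu,\quad\ell=v-u,\quad k=pq/\ell^2 .
\]
First variations, denoted by dots, satisfy
\begin{equation}\label{area}
\ell\dot\mu=p\dot u+q\dot v .
\end{equation}
Let $Y$ be large and $0<s\le1$. A subscript $0$ will denote values at $(u,v)=(s,Y)$. We claim that along the arc $\mu=\mu_0$ we have $k<k_0$ for $v<Y$, and $dk/dv>0$ at $v=Y$.

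By \eqref{asym}, $\Theta=y/2+3\sqrt y+O(\log Y)$ on $[0,Y]$. Hence $u+v=Y+O(\sqrt Y)$ on the arc. If $u\le\sqrt Y$, then $\ell=Y+O(\sqrt Y)$ and $p,q=Y/4+O(\sqrt Y)$. Also $\Theta'(u)+\Theta'(v)\ge1+\frac12Y^{-1/4}$. By \eqref{area},
\[
\frac1q\frac{d\log k}{dv}=\frac{\Theta'(u)}{p^2}+\frac{\Theta'(v)}{q^2}-\frac2\ell\Big(\frac1p+\frac1q\Big)
\ge\frac{16}{Y^2}\Big(\tfrac12Y^{-1/4}-CY^{-1/2}\Big)>0 .
\]
If $u\ge\sqrt Y$, then $(\sqrt u+\sqrt v)^2\ge Y+Y^{3/4}$, and so
\[
2\sqrt k\le\frac{p+q}{\ell}=\av_{[u,v]}\Theta'
=\frac12+\frac3{\sqrt u+\sqrt v}+O\Big(\frac{\log Y}Y\Big)
\le\frac12+\frac3{\sqrt Y}-Y^{-3/4}.
\]
On the other hand $p_0-q_0=O(\sqrt Y)$, so $2\sqrt{k_0}=\frac12+3Y^{-1/2}+O(Y^{-1}\log Y)$. This proves the claim.

Set
\[
\omega=\frac{p_0}{q_0},\qquad K_*=\frac{\omega}{\ell_0^2},\qquad
\Delta=\frac{\mu_0+2}{q_0}-1,\qquad L_1=Y+3,
\]
and let $\alpha=\ell_0\Theta'(s)/q_0$, $\beta=\ell_0\Theta'(Y)/q_0$. We have $\mu_0=Y/4+2\sqrt Y+O(\log Y)$ and $q_0=Y/4+\sqrt Y+O(\log Y)$. Hence, uniformly in $s$ as $Y\to\infty$,
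\[
\sqrt Y\,\Delta\to4,\qquad\omega\to1,\qquad\beta\to2 .
\]
We fix a large $Y$.

By \eqref{T}, the profile corresponding to a value of $\mathcal T$ is
\begin{equation}\label{prof}
-\Delta-Q+\frac Q{q_0}\big(2+\Theta(y/w)\big),\qquad w=\sqrt{P/\omega Q}.
\end{equation}
So the map factors through $(Q,w)$, and it suffices to study the induced map $(Q,w)\mapsto(Q',w')$. For the profile \eqref{prof}, the point $(\bar u,\bar v)=(wu,wv)$ and the new parameters are determined by
\begin{equation}\label{map}
\mu=q_0\Big(1+\frac\Delta Q\Big)-2,\qquad\frac{Q^2k}{w^2}=k_0,\qquad
Q'=\frac{Qq}{q_0},\qquad w'=\sqrt{\frac p{\omega q}} .
\end{equation}
For $Q=w=1$ these equations hold with $(u,v)=(s,Y)$ and $Q'=w'=1$. By the claim, this profile is admissible. So it is a fixed point.

{\it The differential.} Put $\zeta=\dot u/\ell_0$. From \eqref{area} and the first equation of \eqref{map},
\[
\frac{\dot\ell}{\ell_0}=-\Delta\dot Q-(\omega+1)\zeta,\qquad
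\frac{\dot p}{p_0}=-\frac{\Delta\dot Q+\alpha\zeta}{\omega},\qquad
\frac{\dot q}{q_0}=-(\beta-1)\Delta\dot Q-\beta\omega\zeta .
\]
The second equation of \eqref{map} gives $\dot p/p_0+\dot q/q_0=2(\dot\ell/\ell_0+\dot w-\dot Q)$. Therefore
\[
\zeta=-e\big(\dot w+O(1)\dot Q\big),\qquad e=\frac{2}{\alpha/\omega+\beta\omega-2\omega-2},
\]
where $O(1)$ is uniform in $s$. The last two equations give
\[
\dot Q'=\big(1-(\beta-1)\Delta\big)\dot Q-\beta\omega\zeta,\qquad
\dot w'=\dot w-\dot Q'-\Delta\dot Q-(\omega+1)\zeta .
\]
Call this linear map $J$. Adding the first row of $I-J$ to the second, we find
\[
\det(I-J)=e\big(\beta\omega+\Delta(1+\omega-\beta)\big).
\]
Now let $s\to0$. By \eqref{asym}, $\alpha\to\infty$, so $e\to0$ through positive values. The matrix $J$ tends to a triangular matrix with the distinct eigenvalues $1-(\beta-1)\Delta\in(0,1)$ and $1$. For small $s$ its eigenvalues are therefore real and positive, and one of them is less than $1$. Since $\det(I-J)>0$, so is the other. \qed

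\medskip\noindent{\bf Proof of Theorem 2.1.} The small parameters are fixed in the order in which they appear.

{\it Step 1: the family.} By Lemma 2.5, a small closed ball $\mathcal K$ around $\theta_0$, in a suitable norm, is mapped into its interior. Since $q_0>8$, we may assume that $b+\Delta\le-1/2$ on $\mathcal K$. By Lemma 2.3(a) we can fix $\ep$ so that the smooth profiles
\[
H^\ep_\theta=b+\bar d\,\Theta^{g_\ep}_{\sigma,c},\qquad\theta\in\mathcal K,
\]
are admissible and $\mathcal T(H^\ep_\theta)\in\operatorname{int}\mathcal K$. They form the family $\mathcal F$. They are constant for $y\le0$, so we can fix $L_0$ with
\begin{equation}\label{L0}
\av_{[s,y]}(H^\ep_\theta+\Delta)\le-\tfrac14\qquad(s\le-L_0,\ s\le y\le L_1+1,\ \theta\in\mathcal K).
\end{equation}

{\it Step 2: the wall and the first dip.} Apply Lemma 2.4 to $\mathcal F$, and put
\[
M_1^2=\frac{2K_*}{\nu q_0^2},\qquad M_2^2=\frac{2\sqrt{K_*\omega}}{\nu q_0}.
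\]
As $\nu\to0$, the contact data satisfy $\sigma\to0$ and
\[
(2c/M_1^2)^{-1/2}\to\sigma_1:=q_0^{-1}\sqrt{K_*Q/P},\qquad \bar d\sigma_1\to Q/q_0 .
\]
Add the force $-M_1\delta_1^{-1/2}g_{\ep_1}((\phi-\nu)/\delta_1)$. Take $\nu$ small, then $\ep_1$ small, then $\delta_1$ small. We use Lemma 2.2 with $s_0=L$ slightly larger than the value of $y$ at which the inner solution first reaches $1$. By Lemma 2.3,
\[
H^+\le-Q+2Q/q_0+o(1)<0\qquad\text{for }y\le L,
\]
so \eqref{below} holds.

By Lemmas 2.2 and 2.3(b), the new solution has a first contact with the level $a=\nu+\delta_1$. Its data $(b,\bar d,\sigma,\nu c)$ are as close as we wish to
\[
\big(-Q+2Q/q_0,\ \sqrt{PQ/K_*},\ \sigma_1,\ 2P/Q\big).
\]
All of this is uniform on $\mathcal K$, by compactness. Comparing with \eqref{T}, we can fix $\nu,\ep_1,\delta_1$ so that $a<\Delta/4$ and
\begin{equation}\label{trap}
(b-\Delta,\ \bar d,\ \sigma,\ c/M_2^2)\in\operatorname{int}\mathcal K,\qquad0<\bar v<L_1-2 .
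\end{equation}

The added force changes the potential on $(-\infty,a]$ by $O(\delta_1^{1/2})$, and only above the level $\nu$. So for small $\delta_1$ the potential is positive on $(0,a]$. Modify it above the level $a$ to obtain a smooth $W_1\ge0$ supported in $[0,\Delta)$. This does not affect the first contact. By persistence, we can fix $\rho>0$ such that every profile within $C^1$ distance $\rho$ of $\mathcal F$ has, for the potential $W_1$, a first contact with $a$ satisfying \eqref{trap}.

{\it Step 3: the second dip.} For $\theta\in\mathcal K$ and $y\le L_1+1$, the inner solutions with $g=g_\ep$ are bounded above by a constant $\psi_0$. Choose $G\in C_c^\infty(\R)$ with $G'=g_\ep$ on $(-\infty,\psi_0+1]$, and set
\[
W(\phi)=W_1(\phi)-4M_2\delta^{1/2}G\big((\phi-a)/\delta\big).
\]
Since $W_1(a)>0$, for small $\delta$ this function is nonnegative and supported in $[0,\Delta)$. Moreover $\|W'\|_{C^{1,\gamma}}\le C\delta^{-3/2-\gamma}$. Hence the terms with $j<0$ contribute $O(\delta^{1/2-\gamma})$ to $V_n'$ in $C^{1,\gamma}$, uniformly in $n$. The terms with $j>0$ vanish for $\phi\le\Delta$. We may omit them, because the resulting solution will satisfy $\phi\le\Delta/2$.

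Suppose that the theorem fails along a sequence $\delta_i\to0$, $n_i$, $H_i$. After passing to a subsequence, $H_i$ converges in $C^1$ to a profile within distance $\rho$ of $\mathcal F$. Apply Lemma 2.2 with
\[
N=W_1'/4,\qquad g=G',\qquad M=M_2,\qquad s_0=-L_0,\qquad L=L_1+1,
\]
including the terms with $j<0$ in $N_i$. By \eqref{trap}, $H^+-\Delta\in\mathcal F$. So \eqref{below} follows from \eqref{L0}. Part (a) of the lemma gives $\phi\le a+C\delta_i<\Delta/2$. Part (b) shows that the new profile tends to an element of $\mathcal F$ in $C^{1,\gamma}$. This is a contradiction. \qed

\section{Non-concentration of the mass}

We return to the coordinates $(u,r)$ and to the system \eqref{Bondi}. Put $R=(L_0+L_1)/2$. Let $\mathcal O$ be the set of functions $r\mapsto H(2r-L_0)$, where $H$ is within distance $\rho$ of $\mathcal F$ in $C^{1,\gamma}$. The number $\delta<1/(8R)$ is fixed in the next proof, and later constants may depend on it.

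We first record some estimates for \eqref{Bondi} on bounded intervals of $r$. The averaging map $h\mapsto\phi$ is bounded on each $C^{k,\gamma}$. We also have
\[
r\phi_r=h-\phi,\qquad r\phi_{rr}=h_r-2\phi_r,\qquad(r\phi_r^2)_r=2\phi_rh_r-3\phi_r^2 .
\]
So if $h$ is bounded in $C^{1,\gamma}$, then
\begin{equation}\label{metric}
\|A-1\|_{C^{2,\gamma}}+\|B-1\|_{C^{2,\gamma}}\le C\kappa,\qquad\|rV'(\phi)\|_{C^2}\le C .
\end{equation}
The corresponding higher estimates are linear in the highest derivative of $h$. As in \cite{Ch86,Chae}, iteration along the incoming rays $dr/du=-B/2$ therefore gives a unique local solution. It stays smooth as long as $h$ is bounded in $C^{1,\gamma}$.

\medskip\noindent{\bf Proof of Lemma 1.2.} Translate $u_n$ to $0$, divide $u$ and $r$ by $\delta^n$, and subtract $n\Delta$ from $\phi$. This turns \eqref{Bondi} into the same system, with the same $\kappa$ and with the potential $V_n$.

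Let $h^0$ be the solution for $\kappa=0$ with the same data, and let $\bar v$ be given by Theorem 2.1. Put
\[
T=\bar v+(1-\delta)L_0\le2(R-1).
\]
Theorem 2.1 controls $h^0$ for $0\le u\le T$, $r\le\delta(R+\frac12)+\frac12(T-u)$. For a small fixed $\eta_0>0$ this set contains the trapezoid
\[
\mathcal D=\{0\le u\le T,\ r\le\delta(R+\tfrac14)+(\tfrac12+\eta_0)(T-u)\},
\]
whose base lies in $r\le R$. As long as $|B-1|<2\eta_0$, incoming rays traced backwards stay in $\mathcal D$.

On $\{\phi\le\Delta\}$ every derivative of $V_n$ is bounded uniformly in $n$. Assume, as a bootstrap hypothesis, that $\phi\le\Delta$ and that the $C^{1,\gamma}$ norm of $h$ is at most a large constant. By \eqref{metric},
\begin{equation}\label{pert}
h_u-\tfrac12Bh_r=-\tfrac12rV_n'(\phi)+o(1)\quad\text{in }C^{1,\gamma}.
\end{equation}
Here and below, $o(1)$ refers to $\kappa\to0$ and is uniform in $n$ and in the data.

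Gronwall's inequality gives $h-h^0=o(1)$ uniformly, so $\phi\le\Delta/2+o(1)$. The function
\[
\partial_r\big(rV_n'(\phi)\big)=V_n'(\phi)+V_n''(\phi)(h-\phi)
\]
is then bounded independently of the bootstrap constant, and hence so is $h_r$. The same follows for the $C^2$ norm of $rV_n'(\phi)$, and then for the $C^{1,\gamma}$ norm of $h$. This closes the bootstrap. The solution is smooth on $\mathcal D$, and $|A-1|+|B-1|\le C\kappa$ there.

Integrating \eqref{pert}, write
\[
h(T,r)=h(0,\chi(r))+S(r),
\]
where $\chi(r)$ is the initial radius of the incoming ray through $(T,r)$. The rays converge in $C^2$ to those of Minkowski space. The term $rV_n'(\phi)$ converges uniformly and is bounded in $C^2$. By interpolation, $S$ differs from its value for $\kappa=0$ by $o(1)$ in $C^{1,\gamma}$.

The function $r\mapsto h(0,\chi(\delta r))$ differs from its value for $\kappa=0$ by $o(1)$ uniformly. Its derivative has $C^\gamma$ norm at most $C_1\delta$, where $C_1$ depends only on $\mathcal O$. Thus the profile corresponding to $h(T,\delta\,\cdot)-\Delta$ is within
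\[
\rho/2+C_2\delta+o(1)
\]
of $\mathcal F$, where $C_2$ depends only on $\mathcal O$. Fix $\delta$ so small that Theorem 2.1 applies and $C_2\delta<\rho/4$. Then take $\kappa$ small. The lemma follows with $u_{n+1}=u_n+\delta^nT$. \qed

\medskip\noindent{\bf Proof of Lemma 1.3.} Lemma 1.2 gives the times $u_n$ inductively, and $u_*\le2(R-1)/(1-\delta)$. Let $D=\partial_u-\frac12B\partial_r$. The Einstein equations give the usual identities
\begin{equation}\label{mass}
m_r=\kappa r^2\Big(\frac{B}{2A}\phi_r^2+V\Big),\qquad
Dm=-\kappa r^2\Big(\frac{(D\phi)^2}{A}+\frac{B}{2}V\Big).
\end{equation}
As long as $B>0$, the mass is therefore nonnegative, increases with $r$, and decreases along incoming rays. As long as $2m/r\le1/2$, we also have
\begin{equation}\label{logA}
0\le\partial_r\log A\le4m_r/r .
\end{equation}

Let $r=r_j(u)$ be the incoming ray through $(u_j,R\delta^j)$. By \eqref{ind} and \eqref{mass}, $m\le C\kappa\delta^j$ on this ray for $u\ge u_j$. Also $m\le\kappa E$ everywhere. It suffices to work inside an incoming ray with arbitrarily large initial radius.

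We make the bootstrap assumptions
\begin{equation}\label{boot}
2m/r\le\tfrac12,\qquad r_j(u)\ge\tfrac12\delta^j\quad(u\ge u_j).
\end{equation}
They hold at $u=0$ for small $\kappa$. Let $u_n\le u\le u_{n+1}$. We estimate three kinds of region.
\begin{itemize}
\item For $r\le r_{n+1}(u)$, Lemma 1.2 gives $2m/r\le C\kappa$ and $\log A\le C\kappa$.
\item In a shell $r_{j+1}\le r\le r_j$ with $0\le j\le n$, we have $m\le C\kappa\delta^j$ and $r\ge\delta^{j+1}/2$.
\item For $r\ge r_0$, we have $m\le\kappa E$ and $r\ge1/2$.
\end{itemize}
Thus $2m/r\le C\kappa$ everywhere, with $C$ independent of $n$. By \eqref{logA}, $\log A$ increases by at most $C\kappa$ across each region. Therefore
\[
B\le A\le e^{C\kappa(n-j+2)}\ \text{ on }r=r_j,\qquad A\le e^{C\kappa(n+3)}\le2^{n+1}\ \text{ everywhere}.
\]
Integrating $dr_j/du=-B/2$, we obtain
\[
r_j(u)\ge R\delta^j-(R-1)\sum_{n\ge j}\delta^ne^{C\kappa(n-j+2)}\ge\tfrac34\delta^j
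\]
for small $\kappa$, because $R\delta<1/8$. This improves \eqref{boot}.

It remains to check that the solution cannot break down for $u\le u_{n+1}$ and $r\ge r_{n+1}(u)$. There $r$ is bounded below, and $A,B$ are bounded above and below. By \eqref{mass}, $\int r^2\phi_r^2\,dr$ is bounded. Since $\phi$ is bounded on $r=r_{n+1}$, it is bounded throughout. The second equation of \eqref{Bondi} then bounds $B_r$. The transport equation bounds $h$, and successively its derivatives, by Gronwall's inequality. This is the extension principle of \cite{Dafermos} in the present setting. \qed

\medskip\noindent{\bf Proof of Theorem 1.1.} The potential \eqref{pot} has the stated form, with $e^{\lambda\Delta}=\delta^{-2}$. Choose $\phi_*\in C_c^\infty([0,\infty))$ such that $(r\phi_*)'$, restricted to $[0,R]$, lies in the interior of $\mathcal O$. All smooth data close to $\phi_*$ in $X$ satisfy the hypotheses of Lemma 1.3 with the same $E$. For small $\kappa$ this gives the solution and (i).

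By \eqref{ind}, $\phi(u_n,0)=n\Delta+O(1)$. Since $u_*<\infty$, $\phi_u$ is unbounded on the centre. At $r=0$, \eqref{Bondi} gives $\phi_u=\phi_r$, and so $g^{\mu\nu}\partial_\mu\phi\,\partial_\nu\phi=-\phi_u^2$. By \eqref{ES},
\[
R_{\mu\nu}R^{\mu\nu}-\tfrac14(R^\mu_\mu)^2=3\kappa^2\phi_u^4\quad\text{at }r=0,
\]
which proves (ii).

Thus the centre cannot be continued beyond the proper time $u_*$. Each outgoing cone $u<u_*$ is complete, because $A\,dr$ is an affine element and $A\ge1$. So $\{0\le u<u_*\}$ is the whole maximal spherically symmetric development of the data.

Along an incoming radial null geodesic, $r$ is a concave function of the affine parameter $s$, by the Raychaudhuri equation. If $dr/ds=-1$ at $u=0$, then
\[
s\le r(0)-r(s)\le\frac12\int_0^{u_*}\sup_rB\,du\le(R-1)\sum_{n\ge0}2^{n+1}\delta^n<\infty .
\]
This proves (iii). Finally, rescaling $\phi$ and $V$ as after \eqref{ES} gives $\kappa=1$ without changing the metric. \qed

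\medskip\noindent{\bf Proof of Theorem 1.4.} We work before the final rescaling. In the proof of Lemma 1.2, $\phi-n\Delta$ stays in a bounded interval independent of $n$ and $\kappa$. For small $\kappa$, the corresponding values of $\sqrt\kappa\,\phi$ exceed $-1$. On this interval, the rescaled perturbation
\[
\delta^{2n}(\widetilde V-V)(\,\cdot+n\Delta)
\]
tends to $0$ in $C^4$ as $\ep\to0$, uniformly in $n$. It can therefore be included in the term $o(1)$ of \eqref{pert}, and Lemma 1.2 holds for $\widetilde V$.

The remaining arguments use only Lemma 1.2, the sign of the potential, the bound $m\le C\kappa\delta^j$ at $(u_j,R\delta^j)$, and the constant $E$. The last two are uniform for small $\ep$. For $E$, this is because $\widetilde V\le C\phi^4$ on the range of the data. \qed

\end{document}
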